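\documentclass[letterpaper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{times}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}

\newcommand{\eps}{\varepsilon}
\let\phi=\varphi
\newcommand{\E}{\mathbf{E}}
\newcommand{\Ent}{\mathrm{H}}
\newcommand{\Inf}{\mathrm{I}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\proc}[1]{\textnormal{\scshape#1}}
\DeclareMathOperator*{\avg}{avg}

\title{The $\lg\lg n$ Barrier for Hashing in External Memory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Iacono and P\v{a}tra\c{s}cu gave an external-memory dictionary with update
time $O(\lambda/B)$ and optimal query time $O(\log_\lambda n)$, provided that
$\lambda\ge\lg\lg n$ and $\lambda\ge\log_M n$. We determine what happens when
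the first condition is dropped. Updates can still be done in time
$O(\lambda/B)$, with queries in time $O(n^{2^{-\lambda}}+\log_\lambda n)$. Our
main result is a matching cell-probe lower bound: update time $\lambda/B$
forces query time $n^{2^{-O(\lambda)}}$, even for insert-only membership with
constant error.

In particular, polylogarithmic queries require update time
$\Omega(\frac{\lg\lg n}{B})$, where only the trivial $\Omega(\frac1B)$ was
known. This proves a conjecture of Iacono and P\v{a}tra\c{s}cu whenever
$\log_M n=O(\lg\lg n)$, and completes the trade-off for caches of size
$n^{\Omega(1)}$.
\end{abstract}

\section{Introduction}

\paragraph{Buffered dictionaries.}
A dictionary stores up to $n$ keys with associated data, and supports
insertions, deletions and exact lookups. We study it in the external memory
model~\cite{AV88}. Memory is read and written in pages of $B$ words, each such
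transfer costs one unit, and a cache of $M$ words can be used at no cost. We
write $t_u$ for the amortized update time and $t_q$ for the query time. Words
have $\Theta(\lg n)$ bits, and a key with its data takes $O(1)$ words. As
in~\cite{IP12}, we assume $B\ge\lg n$, $M\ge B^{1+\eps}$ and $n\ge M^{1+\eps}$.

Merely recording the updates costs $\Theta(1/B)$ each. The question is how
much more must be paid to make the record searchable. Buffer trees and their
variants~\cite{Arge03,BF03} pay a logarithmic factor for $t_q=O(\lg n)$. If
they are held to $t_u=O(\lambda/B)$, for $\lambda\ge\log_M n$, they answer
queries in time $O(n^{1/\lambda}\lg n)$. Iacono and P\v{a}tra\c{s}cu did much
better by hashing the keys and moving only short pieces of the hash values:

\begin{theorem}[\cite{IP12}]\label{thm:ip}
For $\max\{\lg\lg n,\log_M n\}\le\lambda\le B$, there is a linear-space Las
Vegas dictionary with $t_u=O(\lambda/B)$ and, with high probability,
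$t_q=O(\log_\lambda n)$.
\end{theorem}

They also showed that $t_u\le\lambda/B\le1-\eps$ implies
$t_q=\Omega(\log_\lambda n)$, so the query time is optimal wherever the theorem
applies.

\paragraph{The $\lg\lg n$ barrier.}
Theorem~\ref{thm:ip} stops at
$t_u^{\min}=\frac1B\max\{\lg\lg n,\log_M n\}$. The term $\log_M n$ is the cost
of sorting, and is constant for a cache of polynomial size. The term $\lg\lg n$
is the depth of a recursion, and does not go away for any cache size. Conway,
Farach-Colton and Shilane~\cite{CFS18} later found simpler and cache-oblivious
dictionaries with the same trade-off, and met the same two terms. Iacono and
P\v{a}tra\c{s}cu singled out $t_u\in[\frac1B,\frac{\lg\lg n}{B}]$ as the range
left to be understood. They conjectured that $t_u=o(t_u^{\min})$ rules out
polylogarithmic queries.

We first extend their theorem to this range.

\begin{theorem}\label{thm:ub}
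For $\max\{2,\log_M n\}\le\lambda\le B$, there is a linear-space Las Vegas
dictionary with
\[ t_u=O(\lambda/B),\qquad t_q=O\big(n^{2^{-\lambda}}+\log_\lambda n\big). \]
The query bound holds in expectation, and with high probability if each key is
updated $O(1)$ times.
\end{theorem}

For $\lambda\ge\lg\lg n$ this is the bound of Theorem~\ref{thm:ip}. For smaller
$\lambda$, it lowers the exponent of $n$ from the $1/\lambda$ of buffer trees
to $2^{-\lambda}$. The construction is short. It runs the merging schedule of
the character queues of~\cite{CFS18} with a large branching factor, which
amounts to stopping the recursion of~\cite{IP12} early.

\paragraph{Lower bounds.}
Our main contribution is that this doubly exponential dependence on $\lambda$
is the right one.

\begin{theorem}\label{thm:lb}
For every $\eps>0$ there is a constant $C$ such that the following holds for
large $n$. Consider a randomized cell-probe data structure for membership in
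the universe $[2n]$ under $n$ insertions, with pages of $B\ge\lg n$ words and a
cache of $M\le n^{1-\eps}$ words. Each query may err with probability $1/3$.
Suppose the expected amortized insertion time is at most $\lambda/B$, where
$\lambda\ge1$, and the expected query time is at most $t_q$, where $t_q\ge2$.
Then
\[ t_q\ \ge\ n^{2^{-C\lambda}}. \]
\end{theorem}

The theorem assumes nothing about space or about the representation of keys.
Since it tolerates constant error, it also applies to approximate membership
filters. Solving Theorems~\ref{thm:ub} and~\ref{thm:lb} for $\lambda$ gives the
following (see Figure~\ref{fig:tradeoffs}).

\begin{corollary}\label{cor:tight}
Let $M=n^{\Omega(1)}$. There is a constant $\delta>0$ such that, for
$\lg n\le t_q\le n^\delta$, the optimal update time of a dictionary with
expected query time $O(t_q)$ is
\[ t_u=\Theta\Big(\frac1B\,\lg\frac{\lg n}{\lg t_q}\Big). \]
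\end{corollary}

\begin{figure}
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|cc|c}
Query time & Earlier upper bound & Earlier lower bound & This paper\\ \hline
$\lg^c n$, for $c\ge1$ & $O(\lg\lg n)$ & $\Omega(1)$ & $\Theta(\lg\lg n)$\\
$2^{\sqrt{\lg n}}$ & $O(\lg\lg n)$ & $\Omega(1)$ & $\Theta(\lg\lg n)$\\
$n^{1/\lg\lg n}$ & $O(\lg\lg n)$ & $\Omega(1)$ & $\Theta(\lg\lg\lg n)$
\end{tabular}
\caption{Bounds on $B\cdot t_u$ for several query times, when
$M=n^{\Omega(1)}$.}\label{fig:tradeoffs}
\end{figure}

Queries faster than $\lg n$ are covered as well: the optimal update time is
then the larger of $\frac{\lg\lg n}{B}$ and the bound of~\cite{IP12}. If
$t_u=o(\frac{\lg\lg n}{B})$, Theorem~\ref{thm:lb} gives
$t_q\ge2^{(\lg n)^{1-o(1)}}$. This proves the conjecture whenever
$\log_M n=O(\lg\lg n)$. For smaller caches the lower bound still holds, but we
do not show that the term $\log_M n$ is needed too. As noted in~\cite{IP12},
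doing so would prove a superlinear lower bound for sorting.

Lower bounds for buffered hashing began with Wei, Yi and Zhang~\cite{WYZ09}.
In the cell-probe model, Yi and Zhang~\cite{YZ10} showed that subconstant
updates keep the query time bounded away from $1$. Verbin and
Zhang~\cite{VZ10} raised this to $\Omega(\log_B n)$, and~\cite{IP12} to
$\Omega(\log_\lambda n)$. None of these bounds constrains a structure that may
spend $O(\lg n)$ time per query. Stronger bounds are known for restricted
algorithms, by Brodal and Fagerberg~\cite{BF03} in the comparison model and by
Wang, Lu and Chen~\cite{WLC26} for stacks of merged runs. They do not apply
once keys can be hashed and split into pieces. The cell-probe bounds of Li,
Liang, Yu and Zhou~\cite{LLYZ23} concern dictionaries with very little spare
space.

Our proof starts from the information transfer tree of P\v{a}tra\c{s}cu and
Demaine~\cite{PD06}. The usual argument finds $\Omega(1)$ bits per key at each
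of $\lg n$ levels, which is only the trivial bound. We instead look at windows
of $\ell$ consecutive levels. The cells transferred in a window must describe a
sparse set that contains most of the recent keys. We show that no such set can
be assembled from short summaries, each written soon after its own keys arrived
and unrelated to the keys before them. This constraint applies separately to
$\ell=2^a$ for about $\lg\frac{\lg n}{\lg t_q}$ values of $a$, and an entropy
potential lets us add up the costs.

\section{Upper Bound}

The dictionary is a log of updates with a hierarchy of indexes over it. We
describe the hierarchy in \S\ref{s:nodes} and the operations in
\S\ref{s:ops}, and bound their costs in \S\ref{s:analysis}. These subsections
assume $\lambda<\frac12\lg\lg n$. The remaining values are handled in
\S\ref{s:together}.

\subsection{The log and its indexes}\label{s:nodes}

Each update is appended to a log, a deletion being an entry with a special
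mark. A query for $x$ only has to find the newest entry with key $x$. When the
log reaches $2n$ entries, we sort it, drop the obsolete entries, and rebuild
from the at most $n$ live keys. This raises the amortized cost by a constant
factor plus $O(\frac1B\log_M n)$.

\paragraph{Nodes.}
Let $K=2^{\lceil\lambda\rceil+1}$ and $g=\lceil(\lg n)/K\rceil$, so that
$gK=O(\lg n)$. Let $N_0$ be the power of two in $[B\lg n,2B\lg n)$. A
\emph{node} of level $i$ is an aligned interval of $N_02^{gi}$ log positions,
and it is \emph{complete} once all of them are filled. Only levels
$0,\dots,K-1$ have complete nodes. A \emph{root} is a complete node whose
parent is not complete. There are at most $K2^g$ roots, and they partition the
log apart from a tail of fewer than $N_0$ entries.

Let $r(i)$ be the largest power of two dividing $i$, with $r(0)=K$, and let
\[ h(i)=\lg N_0+g\,(i+r(i)). \]
For $1\le i<K$ we have $r(i-r(i))\ge2r(i)$, and therefore
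\begin{equation}\label{eq:h}
h(i-r(i))\ \ge\ h(i).
\end{equation}
We hash the keys to strings of $h(0)=O(\lg n)$ bits with a
$\Theta(\lg n)$-wise independent function, which is kept in cache. The
\emph{$i$-fingerprint} of a key is the first $h(i)$ bits of its hash.

\paragraph{Contents of a node.}
A complete node of level $i$ stores two kinds of sorted lists, each with one
record per log entry of the node.
\begin{itemize}
\item The \emph{index}, if $i\ge1$. A record holds the $i$-fingerprint of the
entry and a \emph{tag}, which names the descendant of level $i-r(i)$ containing
the entry. Records with equal fingerprints are ordered from the newest tag to
the oldest.
\item A \emph{$t$-extract} for each power of two $t<r(i)$. It holds the
$(i+t)$-fingerprints. Here $r(i+t)=t$, so these have
$\lg N_0+g(i+2t)\le h(i)$ bits.
\end{itemize}
We store a list by the differences of consecutive values, in Elias's
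$\gamma$-code, and begin each page with an explicit value. By concavity of the
logarithm, $m$ sorted values of $h$ bits take $O(m\lg(2+2^h/m))$ bits in the
worst case. An index thus takes $O(g\,r(i))$ bits per entry, and a $t$-extract
takes $O(gt)$. Every list has at least $B\lg n$ records, so rounding up to
whole pages costs only a constant factor.

\subsection{Implementation of the operations}\label{s:ops}

\paragraph{Update.}
We append the entry and then process the nodes it completes, in increasing
order of level. At level $0$, we hash the keys and sort their
$0$-fingerprints. At level $i\ge1$, we build the index by merging the
$r(i)$-extracts of the $2^{g\,r(i)}$ descendants of level $i-r(i)$, attaching
tags as we read them. In both cases we then produce the extracts of the new
node in decreasing order of $t$, each by truncating the values of the previous
list.

The lists of a level-$i$ node are discarded when its ancestor of level
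$i+r(i)$ becomes complete. All its extracts have been used by then.

\paragraph{Query.}
The procedure $\proc{Search}(u,x)$ returns the newest entry of node $u$ with
key $x$, or fails if there is none. At level $0$ it scans the entries of $u$.
At level $i\ge1$ it finds the $i$-fingerprint of $x$ in the index by binary
search, and goes through the matching records in order. For each new tag it
calls \proc{Search} on that descendant, and it stops at the first success. A
query scans the tail of the log, and then searches the roots from newest to
oldest until one succeeds. By induction on the level, the answer is correct for
every hash function.

From a root of level $i^*$, the recursion only visits levels obtained by
clearing low-order bits of $i^*$. There are at most $1+\lg K$ such levels $i$,
and each has $i^*<i+r(i)$. The parent of the root is incomplete, so none of the
indexes we need has been discarded.

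\subsection{Analysis}\label{s:analysis}

\paragraph{Space usage.}
The undiscarded nodes of level $i$ lie in a single interval of
$N_02^{g(i+r(i))}$ positions. For each level that can have a complete node, we
reserve room for $\min\{2n,N_02^{g(i+r(i))}\}$ entries at $O(g\,r(i))$ bits
each, with a fixed slot for each list. Consider the levels with a given value
$r(i)=r$. At most one of them has capacity cut off at $2n$, and the other
capacities form a geometric series. These levels therefore use $O(ngr)$ bits.
Summing over $r$ gives $O(ngK)$ bits, which is $O(n)$ words.

\paragraph{Update cost.}
Level $0$ costs $O(\frac1B\log_M n)$ per entry. At level $i\ge1$, merging with
fan-in $\Theta(M/B)$ takes $O(1+g\,r(i)/\lg M)$ passes. Each intermediate run
has at least $N_02^{g(i-r(i))}$ values of $h(i)$ bits, so a pass moves
$O(g\,r(i))$ bits per entry. The extracts have geometrically decreasing size
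bounds, and together cost no more than $O(1)$ passes. Since
$\sum_{i=1}^{K-1}r(i)\le K\lg K$ and $\sum_{i=1}^{K-1}r(i)^2\le K^2$, the
number of bits moved per entry is
\[ O\Big(gK\lg K+\frac{(gK)^2}{\lg M}\Big)=O\big((\lambda+\log_M n)\lg n\big). \]
A page has $\Theta(B\lg n)$ bits, so $t_u=O(\lambda/B)$.

\paragraph{Query cost.}
Call an entry a \emph{decoy} if its key is not $x$ but has the same
$i$-fingerprint as $x$, where $i$ is the level of the root containing it. Let
$Z$ be the number of decoys. A root of level $i$ contributes at most
$N_02^{gi}\cdot2^{-h(i)}\le2^{-g}$ decoys in expectation, so $\E[Z]\le K$.

By~\eqref{eq:h}, fingerprints never get shorter as the recursion descends.
Hence a matching record whose tag leads to a failed call is the record of a
decoy. Each decoy appears in at most $1+\lg K$ visited nodes, and at most
$1+\lg K$ calls succeed. A binary search or a scan of a level-$0$ node costs
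$O(\lg n)$. The query therefore costs
\begin{equation}\label{eq:query}
O\big((K2^g+(1+Z)\lg K)\lg n\big).
\end{equation}

Suppose now that each key has $O(1)$ entries, and let $Z'$ be the number of
distinct keys among the decoys. Given the hash of $x$, this is a sum of
$k$-wise independent indicators with mean at most $K$, where
$k=\Theta(\lg n)$. Thus $\E\binom{Z'}{k}\le K^k/k!$, and Markov's inequality
gives $\Pr[Z'\ge2K+k]\le2^{-k}$. So $Z=O(\lg n)$ with high probability.

\subsection{Putting Everything Together}\label{s:together}

If $\lambda<\frac12\lg\lg n$, then $K\le4\sqrt{\lg n}$, and $2^g$ exceeds every
fixed power of $\lg n$. So~\eqref{eq:query} is
$O(2^{2g})=O(n^{2/K})=O(n^{2^{-\lambda}})$. If $\lambda\ge\frac12\lg\lg n$, we
use Theorem~\ref{thm:ip} with parameter
$\max\{\lambda,\lg\lg n\}\le2\lambda$. Its query bound also holds in
expectation, since a query that runs too long can scan the log instead. This
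proves Theorem~\ref{thm:ub}.

\section{Lower Bounds}

We work in the following model. Cells and their addresses have $O(B\lg n)$
bits. A probe reads or writes one cell. An operation may use unlimited
computation and workspace, and may consult a random tape for free, but only
$O(M\lg n)$ bits of cache survive to the next operation. Inserting a key that
is already present is allowed. Every sequence of $n$ insertions makes at most
$n\lambda/B$ probes in expectation. After any prefix of it, every query makes
at most $t_q$ probes in expectation and errs with probability at most $1/3$.

All constants may depend on $\eps<1$. We assume $\lambda\le\lg\lg n$, as the
theorem is trivial otherwise. By taking a majority over $O(1)$ independent
copies, we reduce the error to $\eta=10^{-4}$. This changes $\lambda$, $M$ and
$t_q$ by constant factors.

\paragraph{The hard distribution.}
Let $U=[2n]$, and let $N=2^L$ be the largest power of two with $N\le\eta|U|$.
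We insert independent uniform keys $X_1,\dots,X_N\in U$. Let $\theta N$ be the
expected number of probes they make, so $\theta=O(\lambda/B)=O(\lambda/\lg n)$.
We write $X_0$ for the random tape, and $X_{<\tau}=(X_0,\dots,X_{\tau-1})$.

A \emph{block} of level $j$ is an aligned interval of $2^j$ insertion times.
For a block $u$, let $X_u$ be its keys and $X_{>u}$ the later keys. Let
$X_{<u}$ be $X_0$ together with the earlier keys, and
$X_{\le u}=(X_{<u},X_u)$.

\paragraph{Transfers.}
A write made at time $\tau$ is \emph{read at scale $k$} if an insertion at some
time $\tau'>\tau$ reads the cell before it is overwritten, and the smallest
block containing $\tau$ and $\tau'$ has level $k$. For a block $u$ of level
$j<k$, let $Y_{u,k}$ list the time, address and contents of each write in $u$
that is read at scale $k$. For a set $\calK$ of scales above $j$, let
$Y_{u,\calK}=(Y_{u,k})_{k\in\calK}$. If $u'\subseteq u$, then $Y_{u',\calK}$ is
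a function of $Y_{u,\calK}$.

The writes in $u$ are determined by $X_{\le u}$, but later keys decide which of
them are read. Let $J$ be a self-delimiting string that lists, for each write
in order, the scales at which it is read. It needs $O(\lg L)$ bits per probe,
so its expected length is $\gamma N$ with $\gamma=o(1)$. Now $Y_{u,\calK}$ is a
function of $X_{\le u}$ and the part of $J$ that concerns $u$. Summing over the
blocks of any one level, we get
\begin{equation}\label{eq:J}
\Ent(J)\le\gamma N,\qquad
\sum_u\Ent(Y_{u,\calK}\mid X_{\le u})\le\gamma N.
\end{equation}

\paragraph{The potential.}
For $0\le j<L$ and a set $\calK$ of scales above $j$, define
\[ \phi(j,\calK)=\frac1N\sum_{u\text{ of level }j}
   \Ent(Y_{u,\calK}\mid X_{<u},J). \]
For other integers $j$, let $\phi(j,\calK)=0$. This quantity counts only what
each block's writes say about its own keys. (Conditioning on the past in this
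way is familiar from information costs for streaming~\cite{BGW20,BGL24}.) Since
$Y_{u,\calK}$ is a function of $(X_{\le u},J)$, the chain rule gives
\begin{equation}\label{eq:chain}
\phi(j,\calK)=\avg_{1\le\tau\le N}\
   \Inf(X_\tau;Y_{u(\tau),\calK}\mid X_{<\tau},J),
\end{equation}
where $u(\tau)$ is the block of level $j$ containing $\tau$.

\begin{observation}\label{obs:phi}
For all integers $j'\le j$ and sets $\calK,\calK'$ of scales above $j$:
\begin{enumerate}
\item[(a)] $\phi(j',\calK)\le\phi(j,\calK)$;
\item[(b)] $\phi(j,\calK\cup\calK')\le\phi(j,\calK)+\phi(j,\calK')$.
\end{enumerate}
Moreover, $\sum_k\phi(k-1,\{k\})=O(\lambda\lg n)$.
\end{observation}

\begin{proof}
Part (a) follows from~\eqref{eq:chain}, because the list of a smaller block is
a function of the list of a larger one. (If $j\ge L$, all the lists are empty.)
Part (b) is subadditivity of entropy. For the last claim, encode each $Y_{u,k}$
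with $u$ of level $k-1$ using $O(B\lg n)$ bits per entry and one final bit.
Distinct entries correspond to distinct reads, so the expected total length is
$O(B\lg n)\cdot\theta N+2N=O(\lambda N\lg n)$.
\end{proof}

For $j'<j$, the difference $\phi(j,\calK)-\phi(j',\calK)$ measures information
about keys that is written only after their level-$j'$ block has ended. Our
main lemma says that every window of scales needs a substantial amount of such
late information. The lemma discounts information by how soon it was written.

\begin{lemma}\label{lem:main}
There is a constant $0<\kappa\le\eps/4$ with the following property. Let $s$
and $\ell$ be integers with
\[ (1-\tfrac\eps2)L\le s\le(1-\tfrac\eps4)L,\qquad
   2\lg t_q+100\le\ell\le\kappa L/\lambda. \]
Let $\calK=(s,s+\ell]$ and $j_i=s-(2^{i+1}-2)\ell$. Then
\[ \sum_{i\ge0}\frac{\phi(j_i,\calK)-\phi(j_{i+1},\calK)}{2^i\ell}\ \ge\ \frac18. \]
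\end{lemma}

We derive Theorem~\ref{thm:lb} from the lemma in \S\ref{s:sum}, and prove the
lemma in \S\ref{s:filter} and \S\ref{s:moment}.

\subsection{Summing over Windows}\label{s:sum}

For $d\ge0$ and $\ell\ge1$, define
\[ \psi(d,\ell)=\frac1\ell\sum_{s\in\mathbb Z}\phi\big(s-d,(s,s+\ell]\big),
   \qquad \Psi(\ell)=\psi(0,\ell). \]
Only finitely many terms are nonzero. By Observation~\ref{obs:phi},
$\psi(d,\ell)$ is nonincreasing in $d$, and $\Psi(1)=O(\lambda\lg n)$.

Let $D$ be a multiple of $\ell$. Cut the window $(s,s+D]$ into pieces of length
$\ell$, apply Observation~\ref{obs:phi}(b), and sum over $s$. This gives
\[ \Psi(D)\ \le\ \avg_{0\le a<D/\ell}\psi(a\ell,\ell). \]
In particular $\Psi(D)\le\Psi(\ell)$. If $D=2d$ and $\ell$ divides $d$, half of
the terms are at most $\psi(d,\ell)$ and the rest are at most $\Psi(\ell)$.
Hence
\begin{equation}\label{eq:drop}
\Psi(\ell)-\psi(d,\ell)\ \le\ 2\big(\Psi(\ell)-\Psi(2d)\big).
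\end{equation}

Fix a power of two $\ell$ allowed by Lemma~\ref{lem:main}, and sum the lemma
over its at least $\eps L/5$ values of $s$. Every numerator is nonnegative for
every integer $s$, so we may extend the sum to all $s$. With
$d_i=(2^{i+1}-2)\ell$, and using $d_{i+1}\le2^{i+2}\ell$ and~\eqref{eq:drop},
\[ \frac{\eps L}{40}
   \ \le\ \sum_{i\ge0}2^{-i}\big(\psi(d_i,\ell)-\psi(d_{i+1},\ell)\big)
   \ \le\ 2\sum_{i\ge0}2^{-i}\big(\Psi(\ell)-\Psi(2^{i+3}\ell)\big). \]
Now sum over $\ell$. The sequence $\Psi(1),\Psi(2),\Psi(4),\dots$ is
nonnegative and nonincreasing, so for each $i$ the differences on the right add
up to at most $(i+3)\Psi(1)$. If $T$ powers of two are allowed, then
\[ T\cdot\frac{\eps L}{40}\ \le\ 2\sum_{i\ge0}2^{-i}(i+3)\,\Psi(1)
   \ =\ 16\,\Psi(1)\ =\ O(\lambda\lg n). \]
Thus $T=O(\lambda)$, which means that
$\kappa L/\lambda\le2^{O(\lambda)}(2\lg t_q+100)$. Since $t_q\ge2$ and
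$\lambda\ge1$, we conclude that $\lg t_q\ge2^{-O(\lambda)}\lg n$. This is
Theorem~\ref{thm:lb}.

\subsection{From Queries to Sparse Sets}\label{s:filter}

Fix $s$, $\ell$ and $\calK$ as in Lemma~\ref{lem:main}, and abbreviate
$Y_{u,\calK}$ to $Y_u$. Note that $s+\ell\le L$. From now on $v$ denotes a
block of level $s$, and $V$ the block of level $s+\ell$ containing it. When
$\tau$ is given, $v$ is the block containing $\tau$.

For $A\subseteq U$ and $f:U\to\mathbb R$, let $\mu(A)=|A|/|U|$ and
$f[A]=\frac1{|U|}\sum_{x\in A}f(x)$. The \emph{density} of $X_\tau$ given a
variable $G$ is the random function $x\mapsto|U|\cdot\Pr[X_\tau=x\mid G]$. Let
$p^0_\tau$ be the density of $X_\tau$ given $(X_{<\tau},J,Y_v)$. We show that
these densities put most of their mass on sparse sets.

\begin{lemma}\label{lem:filter}
For small enough $\kappa$, there are random sets $A_V,P_v\subseteq U$ such that
\[ \E\,\mu(A_V)\le2\eta\ \text{ for all }V,\qquad
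   \avg_v\E\,\mu(P_v)\le2t_q2^{-\ell},\qquad
   \avg_\tau\E\,p^0_\tau[A_V\cup P_v]\ge0.9. \]
\end{lemma}

\begin{proof}
For each $x\in U$, run the query for $x$ on a separate copy of the state at the
end of $V$. Let $A_V$ be the set of $x$ that are reported present. At most
$\eta|U|$ keys are really present, so $\E\,\mu(A_V)\le2\eta$. Also
$\Pr[X_\tau\in A_V]\ge1-\eta$ for each $\tau\in V$.

\smallskip\noindent\emph{The sets $P_v$.}
Let $W_v$ be the set of addresses whose last write up to the end of $V$ was
made during $v$. We describe a superset of $W_v$ cheaply, by the device of
H{\aa}stad and Wigderson~\cite{HW07}. Let $R_1,R_2,\dots$ be independent sets of
addresses, each containing every address independently with probability
$2^{-\ell}$. We adjoin them to $X_0$. The data structure does not see them, so
$\phi$ is unchanged. Let $a_v$ be the least index with $R_{a_v}\supseteq W_v$,
and let $P_v$ be the set of $x$ whose query probes an address in $R_{a_v}$.

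Given the keys and the coins of the data structure, $a_v$ is geometric with
mean $2^{\ell|W_v|}$. So Elias's code and Jensen's inequality give
$\Ent(a_v)\le2\ell\,\E|W_v|+1$. Under the same conditioning, an address outside
$W_v$ lies in $R_{a_v}$ with probability $2^{-\ell}$. A query therefore probes
$R_{a_v}\setminus W_v$ with probability at most $t_q2^{-\ell}$. The $2^\ell$
sets $W_v$ with $v\subseteq V$ are disjoint, so on average over $v$ a query
probes $W_v$ with probability at most $t_q2^{-\ell}$. This proves the bound on
$\mu(P_v)$.

\smallskip\noindent\emph{Decoding.}
Let $D_v$ consist of $X_{>v}$, the index $a_v$, and the cache at the end of
$v$. We claim that $F_v=A_V\cup P_v$ is a function of $(X_{<v},Y_v,D_v)$. The
argument is a variant of the query simulation in~\cite{IP12}.

From $X_{<v}$ we compute the memory at the start of $v$. We then replay the
insertions of $V$ that follow $v$. Suppose one of them reads a cell that has
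not been written since $v$ ended. If the cell was written during $v$, its last
such write is now being read at a scale in $\calK$, so it is listed in $Y_v$.
If the address is not listed in $Y_v$, the cell is as it was at the start of
$v$. The replay is thus exact. It gives us the cache at the end of $V$ and the
contents of all cells outside $W_v$. Now run the query for $x$ until it halts
or is about to probe $R_{a_v}$. Either outcome tells us whether $x\in F_v$.

\smallskip\noindent\emph{Removing the side information.}
Let $\rho_\tau$ be the density of $X_\tau$ given $(X_{<\tau},Y_v,D_v)$, and
$\sigma_\tau$ its density given $(X_{<\tau},Y_v)$. By the claim,
$\E\,\rho_\tau[F_v]=\Pr[X_\tau\in F_v]\ge1-\eta$. For a variable $G_v$, put
\[ \delta(G)=\avg_\tau\Inf(X_\tau;G_v\mid X_{<\tau},Y_v)
            =\frac1N\sum_v\Inf(X_v;G_v\mid X_{<v},Y_v). \]
By Pinsker's and Jensen's inequalities, the expected statistical distance
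between $\rho_\tau$ and $\sigma_\tau$, averaged over $\tau$, is at most
$\sqrt{\delta(D)}$. Likewise the distance between $p^0_\tau$ and $\sigma_\tau$
is at most $\sqrt{\delta(J)}$ on average. Hence
\[ \avg_\tau\E\,p^0_\tau[F_v]\ \ge\ 1-\eta-\sqrt{\delta(D)}-\sqrt{\delta(J)}. \]
To bound the two errors, note that for any $G$,
\[ \Inf(X_v;G\mid X_{<v},Y_v)\ \le\ \Inf(X_v,Y_v;G\mid X_{<v})
   \ \le\ \Inf(X_v;G\mid X_{<v})+\Ent(Y_v\mid X_{\le v}). \]
For $G=J$, the first terms on the right sum over $v$ to at most $\Ent(J)$.
So~\eqref{eq:J} gives $\delta(J)\le2\gamma=o(1)$. For $G=X_{>v}$, the first
term is zero. The other two parts of $D_v$ add at most their entropies, and
$\sum_v\E|W_v|\le\theta N$. Therefore
\[ \delta(D)\ \le\ \gamma+2\ell\theta+O(M\lg n)/2^s\ =\ O(\kappa)+o(1). \]
Here we used $\ell\le\kappa L/\lambda$ and $2^s=\Omega(n^{1-\eps/2})$. Choosing
$\kappa$ so that $\delta(D)\le1/400$ completes the proof.
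\end{proof}

\subsection{Sparse Sets Need Late Information}\label{s:moment}

Let $\ell_i=2^i\ell$ and $j_{-1}=s+\ell$. Then a block of level $j_{i-1}$
consists of $2^{\ell_i}$ blocks of level $j_i$. Let $m$ be the largest index
with $j_m\ge0$.

For $0\le i\le m$, let $p^i_\tau$ be the density of $X_\tau$ given
$(X_{<\tau},J,Y_u)$, where $u$ is the block of level $j_i$ containing $\tau$.
Since $j_0=s$, this agrees with our definition of $p^0_\tau$. Let
$p^{m+1}_\tau$ be the density given $(X_{<\tau},J)$ alone. As $i$ decreases,
the conditioning only grows. We will set aside the keys whose density jumps too
much in one step. At time $\tau$, say that $x\in U$
\begin{itemize}
\item passes \emph{test $i$}, for $0\le i\le m$, if
$p^i_\tau(x)\le2^{\ell_i/4}\,p^{i+1}_\tau(x)$;
\item passes \emph{test $m+1$} if $p^{m+1}_\tau(x)\le2$.
\end{itemize}
Let $q^i_\tau(x)=p^i_\tau(x)$ if $x$ passes all the tests $i,\dots,m+1$, and
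$q^i_\tau(x)=0$ otherwise. For $0\le i\le m$ we have
\begin{equation}\label{eq:q}
q^i_\tau(x)\le2^{\ell_i/4}\,q^{i+1}_\tau(x),\qquad
\E\big[q^i_\tau(x)\mid X_{<\tau},J\big]\le2.
\end{equation}
The first inequality is immediate. For the second, note that the outcome of
test $m+1$ is determined by $(X_{<\tau},J)$. If $x$ fails it, then
$q^i_\tau(x)=0$. Otherwise the expectation is at most
$\E[p^i_\tau(x)\mid X_{<\tau},J]=p^{m+1}_\tau(x)\le2$.

The next lemma shows that the mass that passes all tests is well spread.
Averaging over many consecutive blocks smooths a density by more than one test
allows it to sharpen. We write $\|Z\|=\sqrt{\E[Z^2]}$.

\begin{lemma}\label{lem:moment}
For every $x\in U$ and all blocks $v$ and $V$,
\[ \Big\|\avg_{\tau\in v}q^0_\tau(x)\Big\|\le4\cdot2^{\ell/4},\qquad
   \Big\|\avg_{\tau\in V}q^0_\tau(x)\Big\|\le4. \]
\end{lemma}

\begin{proof}
Fix $x$. For $0\le i\le m$ and a block $u$ of level $j_i$, let
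$Z_u=\avg_{\tau\in u}q^i_\tau(x)$. Let $z_i$ be the maximum of $\|Z_u\|$ over
these blocks.

The variable $Z_u$ is a function of $(X_{\le u},J)$, because $Y_u$ is.
By~\eqref{eq:q}, the variable $\bar Z_u=\E[Z_u\mid X_{<u},J]$ lies in $[0,2]$.
As $u$ runs through the blocks of level $j_i$ in order, the variables
$Z_u-\bar Z_u$ are martingale differences. They are thus orthogonal, and each
has norm at most $z_i$. So every block $w$ of level $j_{i-1}$ satisfies
\begin{equation}\label{eq:avg}
\Big\|\avg_{\tau\in w}q^i_\tau(x)\Big\|
 =\Big\|\avg_{u\subseteq w}Z_u\Big\|\ \le\ 2+z_i\,2^{-\ell_i/2}.
\end{equation}

We prove $z_i\le4\cdot2^{\ell_i/4}$ by downward induction on $i$. For $i=m$, it
follows from~\eqref{eq:q} and $q^{m+1}_\tau\le2$. For $i<m$, we
use~\eqref{eq:q} and then~\eqref{eq:avg} with $i+1$ in place of $i$:
\[ z_i\ \le\ 2^{\ell_i/4}\big(2+z_{i+1}2^{-\ell_{i+1}/2}\big)
      \ \le\ 2^{\ell_i/4}\big(2+4\cdot2^{-\ell_{i+1}/4}\big)
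      \ \le\ 4\cdot2^{\ell_i/4}. \]
The case $i=0$ is the first claim. Substituting it in~\eqref{eq:avg} gives the
second.
\end{proof}

\paragraph{Proof of Lemma~\ref{lem:main}.}
Let $\beta$ be the probability that $X_\tau$ fails some test at time $\tau$,
averaged over $\tau$. We bound $\beta$ from both sides.

The set of $x$ that fail some test is determined by $(X_{<\tau},J,Y_v)$, so
$\beta=\avg_\tau\E\,(p^0_\tau-q^0_\tau)[U]$. For any random function $f\ge0$
and any random set $A$, however they are correlated, Cauchy--Schwarz gives
\[ \E\,f[A]\ \le\ \max_x\|f(x)\|\cdot\sqrt{\E\,\mu(A)}. \]
We apply this to $A_V$ and to $P_v$, with the two averages from
Lemma~\ref{lem:moment} as $f$. By Lemma~\ref{lem:filter} and concavity of the
square root,
\[ 0.9\ \le\ \beta+\avg_\tau\E\,q^0_\tau[A_V]+\avg_\tau\E\,q^0_\tau[P_v]
       \ \le\ \beta+4\sqrt{2\eta}+4\cdot2^{\ell/4}\sqrt{2t_q2^{-\ell}}. \]
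Since $\eta=10^{-4}$ and $\ell\ge2\lg t_q+100$, this yields $\beta\ge0.8$.

For the other direction, fix $0\le i\le m$ and let
$\Delta_\tau=\lg\big(p^i_\tau(X_\tau)/p^{i+1}_\tau(X_\tau)\big)$. Its
expectation is the difference of two conditional entropies of $X_\tau$,
so~\eqref{eq:chain} gives
\[ \avg_\tau\E[\Delta_\tau]=\phi(j_i,\calK)-\phi(j_{i+1},\calK). \]
This includes $i=m$, where the second term is zero. The conditioning behind
$p^i_\tau$ determines $p^{i+1}_\tau$, so
$\E[2^{-\Delta_\tau}]\le\E\,p^{i+1}_\tau[U]=1$. As
$\max\{-\Delta,0\}\le2^{-\Delta}$, we get
$\E\max\{\Delta_\tau,0\}\le\E[\Delta_\tau]+1$. Failing test $i$ means
$\Delta_\tau>\ell_i/4$. By Markov's inequality, the average probability of this
is at most
\[ \frac{4}{\ell_i}\big(\phi(j_i,\calK)-\phi(j_{i+1},\calK)+1\big). \]

The mass of $p^{m+1}_\tau$ on the keys where it exceeds $2$ is at most twice
its statistical distance from uniform. Given $X_{<\tau}$, the key $X_\tau$ is
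uniform, and $\sum_\tau\Inf(X_\tau;J\mid X_{<\tau})\le\gamma N$. By Pinsker's
inequality, test $m+1$ is failed with average probability at most
$2\sqrt\gamma$. A union bound over the tests now gives
\[ 0.8\ \le\ \beta\ \le\
   4\sum_{i\ge0}\frac{\phi(j_i,\calK)-\phi(j_{i+1},\calK)}{2^i\ell}
   +\frac8\ell+2\sqrt\gamma. \]
We have $8/\ell\le0.08$ and $\gamma=o(1)$, so the sum is at least $1/8$. This
proves Lemma~\ref{lem:main}, and with it Theorem~\ref{thm:lb}. \qed

\begin{thebibliography}{LLYZ23}

\bibitem[Arg03]{Arge03}
L.~Arge.
The buffer tree: A technique for designing batched external data structures.
\emph{Algorithmica}, 37(1), 2003.

\bibitem[AV88]{AV88}
A.~Aggarwal and J.~S. Vitter.
The input/output complexity of sorting and related problems.
\emph{Communications of the ACM}, 31(9), 1988.

\bibitem[BF03]{BF03}
G.~S. Brodal and R.~Fagerberg.
Lower bounds for external memory dictionaries.
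In \emph{Proc.\ SODA}, 2003.

\bibitem[BGL$^+$24]{BGL24}
M.~Braverman, S.~Garg, Q.~Li, S.~Wang, D.~P. Woodruff, and J.~Zhang.
A new information complexity measure for multi-pass streaming with
applications. In \emph{Proc.\ STOC}, 2024. arXiv:2403.20283.

\bibitem[BGW20]{BGW20}
M.~Braverman, S.~Garg, and D.~P. Woodruff.
The coin problem with applications to data streams.
In \emph{Proc.\ FOCS}, 2020.

\bibitem[CFS18]{CFS18}
A.~Conway, M.~Farach-Colton, and P.~Shilane.
Optimal hashing in external memory.
In \emph{Proc.\ ICALP}, 2018. arXiv:1805.09423.

\bibitem[HW07]{HW07}
J.~H{\aa}stad and A.~Wigderson.
The randomized communication complexity of set disjointness.
\emph{Theory of Computing}, 3, 2007.

\bibitem[IP12]{IP12}
J.~Iacono and M.~P\v{a}tra\c{s}cu.
Using hashing to solve the dictionary problem (in external memory).
In \emph{Proc.\ SODA}, 2012. arXiv:1104.2799.

\bibitem[LLYZ23]{LLYZ23}
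T.~Li, J.~Liang, H.~Yu, and R.~Zhou.
Tight cell-probe lower bounds for dynamic succinct dictionaries.
In \emph{Proc.\ FOCS}, 2023. arXiv:2306.02253.

\bibitem[PD06]{PD06}
M.~P\v{a}tra\c{s}cu and E.~D. Demaine.
Logarithmic lower bounds in the cell-probe model.
\emph{SIAM Journal on Computing}, 35(4), 2006.

\bibitem[VZ10]{VZ10}
E.~Verbin and Q.~Zhang.
The limits of buffering: A tight lower bound for dynamic membership in the
external memory model. In \emph{Proc.\ STOC}, 2010.

\bibitem[WLC26]{WLC26}
S.~Wang, Z.~Lu, and J.~Chen.
The price of order in the logarithmic method. arXiv:2608.06388, 2026.

\bibitem[WYZ09]{WYZ09}
Z.~Wei, K.~Yi, and Q.~Zhang.
Dynamic external hashing: The limit of buffering.
In \emph{Proc.\ SPAA}, 2009. arXiv:0811.3062.

\bibitem[YZ10]{YZ10}
K.~Yi and Q.~Zhang.
On the cell probe complexity of dynamic membership.
In \emph{Proc.\ SODA}, 2010.

\end{thebibliography}

\end{document}
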